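\documentclass[reqno,a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\title{The Born--Oppenheimer approximation for Coulomb molecules\\ without a spectral gap}
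\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about the motion of a molecule whose nuclei are much heavier than its electrons. Starting from the Schr\"odinger equation for electrons and point nuclei, we justify the time-dependent Born--Oppenheimer approximation for almost all initial data with energy below the ionization threshold, on every bounded time interval. No hypothesis is made on the electronic eigenvalues: they may cross with any multiplicity and any order of contact. The proof combines an averaging idea of Ambrosio, Figalli, Friesecke, Giannoulis and Paul \cite{AFFGP} with a resolution of the crossings outside a set of codimension two.

Consider $M$ nuclei with charges $Z_\alpha>0$, masses $\kappa_\alpha/\e^2$ and positions $x=(x_1,\dots,x_M)\in\R^n$, $n=3M$. We give $\R^n$ the Euclidean norm $|x|^2=\sum\kappa_\alpha|x_\alpha|^2$, and derivatives in $x$ refer to orthonormal coordinates. Let $\cH$ be the antisymmetric subspace of $L^2((\R^3\times\mathbb Z_2)^N)$, which describes $N$ electrons. On the time scale of the nuclei, the state $\Psi_t\in L^2(\R^n;\cH)$ solves
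\begin{equation}\label{eq:S}
i\e\partial_t\Psi_t=H_\e\Psi_t,\qquad H_\e=-\frac{\e^2}2\Delta_x+V(x)+U(x),
\end{equation}
where
\begin{equation}\label{eq:V}
V(x)=\sum_{i=1}^N\Bigl(-\frac12\Delta_{r_i}-\sum_\alpha\frac{Z_\alpha}{|r_i-x_\alpha|}\Bigr)+\sum_{i<j}\frac1{|r_i-r_j|}+U_s(x)
\end{equation}
and $U_s(x)=\sum_{\alpha<\beta}Z_\alpha Z_\beta|x_\alpha-x_\beta|^{-1}$. The external potential $U$ is nonnegative, bounded and Lipschitz; the main case is that of an isolated molecule, $U=0$. We set
\[
\Sigma(x)=\inf\sigma_{\rm ess}(V(x)),\qquad \Sigma_*=\inf_x\Sigma(x).
\]
By the HVZ theorem, $\Sigma_*$ is the least energy of the molecule with one electron removed. If the molecule is neutral or positively charged, $V(x)$ has infinitely many eigenvalues below $\Sigma(x)$, by Zhislin's theorem \cite{Z}.

The approximation named after \cite{BO} asserts that, as $\e\to0$, the electrons stay in an eigenspace of $V(x)$ while the nuclei move in the potential given by the eigenvalue. The rigorous results known to us are of two kinds (see also the survey \cite{Jecko}).

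\smallskip\noindent
(a) The approximation holds as long as the eigenvalue, or a group of eigenvalues treated together, is separated from the rest of the spectrum. See \cite{H80,ST} for regular interactions and \cite{H88,MS} for Coulomb interactions.

\smallskip\noindent
(b) The passage through a crossing is understood when its local structure is prescribed. This includes generic crossings of minimal multiplicity \cite{H94}, conical crossings of matrix systems \cite{FG,LT}, and crossings of codimension one with smooth eigenvalues and projections \cite{DFJ,FLR}.

\smallskip
For a general molecule one cannot verify either kind of hypothesis. As far as we know, it has remained open whether the approximation is valid for \eqref{eq:S} once the nuclei can reach an arbitrary crossing. There are two obstacles. At a conical crossing the eigenprojections are discontinuous, and suitably aimed wave packets change level with probability of order one \cite{H94,LT}. Some initial data must therefore be excluded. At a crossing along a hypersurface, the labelling of the eigenvalues by size is itself misleading. For instance, the lowest eigenvalue of ${\rm diag}(y,-y)$ is $-|y|$, but the dynamics never mixes the two components.

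The paper \cite{AFFGP}, which continues \cite{AFG}, does not address this question. It starts from the scalar equation whose potential is the lowest eigenvalue of $V(x)$, and studies its classical limit. What we borrow is its way of excluding initial data. One considers normalized data $\Psi^\e_{0,w}$ depending on a random parameter $w$, such that
\begin{equation}\label{eq:op}
\E\,\rho^{\Psi^\e_{0,w}}\le C_0\,\e^n\,{\rm Id},\qquad\text{where }\rho^\Psi=|\Psi\rangle\langle\Psi|.
\end{equation}
Every unitary evolution preserves this inequality. It yields bounded mean densities, so that small sets are rarely visited. Wave packets whose centres have a bounded probability density in phase space satisfy \eqref{eq:op}, see Example~\ref{ex}.

To deal with the second obstacle we replace the ordered eigenvalues by a manifold $\cM$, made of germs of analytic eigenvalue functions. It carries a local isometry $\pi:\cM\to\R^n$, the eigenvalue $\lambda:\cM\to\R$, and a bundle $\cE$ of eigenvectors with its Berry connection $\nabla$. We show that, for $x$ outside a set of codimension two, the fibres of $\cE$ over $x$ span all the eigenspaces of $V(x)$ below $\Sigma(x)$. Summing over the sheets gives an isometry $\cJ:L^2(\cM;\cE)\to L^2(\R^n;\cH)$, and the Born--Oppenheimer Hamiltonian is
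\begin{equation}\label{eq:h}
h_\e=\frac{\e^2}{2}\nabla^*\nabla+\lambda+U\qquad\text{on }L^2(\cM;\cE).
\end{equation}
Our first result, Theorem~\ref{thm:main}, says that
\begin{equation}\label{eq:main}
\lim_{\e\to0}\E\sup_{|t|\le T}\bigl\|e^{-itH_\e/\e}\Psi^\e_{0,w}-\cJ e^{-ith_\e/\e}\cJ^*\Psi^\e_{0,w}\bigr\|=0\qquad\forall\,T>0
\end{equation}
for all data which satisfy \eqref{eq:op}, are tight in $x$, and have energy below some $E<\Sigma_*$. The data need not be prepared in a single level. No classical trajectory enters the proof, and indeed none need be defined when $U$ is only Lipschitz.

When $U$ is smooth we also obtain classical molecular dynamics, for individual initial data. Almost every solution on $\cM$ of
\begin{equation}\label{eq:newton}
\dot x=p,\qquad\dot p=-\nabla(\lambda+U)
\end{equation}
can be continued unless its level reaches the essential spectrum. In particular, almost every solution with energy below $\Sigma_*$ is global (Theorem~\ref{thm:flow}). The solutions of \eqref{eq:S} follow these trajectories, and the electronic state is parallel transported along them (Theorem~\ref{thm:classical} and Corollary~\ref{cor}). At a crossing, the nuclei thus follow the analytic continuation of their level, which need not keep its place in the ordering. We give no rate of convergence, and we do not describe ionization.

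Several ingredients other than \eqref{eq:op} come from earlier work. The analytic dependence on $x$ is due to Hunziker \cite{Hu}. Lemma~\ref{lem:matrix} is Rellich's argument for one parameter \cite{Re}, run transversally to a hypersurface; see \cite{KP} for a much finer theory. The corrector in Proposition~\ref{prop:compare} adapts the adiabatic theorems without a gap of \cite{AE,Bor,T}. The connection in \eqref{eq:h} goes back to \cite{MT}, and the avoidance argument in Theorem~\ref{thm:flow} is of the type used in \cite{Ai}.

\section{Notation and preliminary results}

Let $S$ be the set of configurations in which two nuclei coincide, and let $\cH^k$ be the subspace of $\cH$ with $k$ derivatives in $L^2$. For $x\notin S$, the operator $V(x)$ is selfadjoint on $\cH^2$. The graph norm of $V(x)-U_s(x)$ is equivalent to the norm of $\cH^2$, uniformly in $x$, and
\begin{equation}\label{eq:lower}
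V(x)\ge U_s(x)-C.
\end{equation}
By Kato's theorem, $H_\e$ is selfadjoint on $H^2(\R^n;\cH)\cap L^2(\R^n;\cH^2)$. Throughout, $0<\e\le1$ and constants do not depend on $\e$.

Hardy's inequality and the bound $\bigl||a|^{-1}-|b|^{-1}\bigr|\le|a-b|/(|a||b|)$ give
\begin{equation}\label{eq:lip}
|\langle u,(V(x)-V(x'))v\rangle|\le\bigl(C|x-x'|+|U_s(x)-U_s(x')|\bigr)\|u\|_{\cH^1}\|v\|_{\cH^1}.
\end{equation}
Hence the resolvent of $V(x)$ is locally Lipschitz in $x\notin S$, and $\Sigma$ is continuous. The set
\[
\cD=\{(x,\mu):\ x\notin S,\ \mu\in\sigma(V(x)),\ \mu<\Sigma(x)\}
\]
is relatively closed in the open set $\{\mu<\Sigma(x)\}$. For $\delta>0$, the number of eigenvalues below $\Sigma(x)-\delta$ is locally bounded. For $u\in\cH^2$ the map $x\mapsto V(x)u\in\cH$ is continuous, by Hardy's inequality and density.

If $g\in C^\infty(\R)$ vanishes near $+\infty$, then $g(V(x))$ vanishes where $U_s$ is large, by \eqref{eq:lower}. Extended by zero on $S$, it is Lipschitz on $\R^n$ in operator norm. This follows from \eqref{eq:lip}, the bound $|\nabla U_s|\le CU_s^2$ and the Helffer--Sj\"ostrand formula.

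We call a subset of $\R^n$ \emph{thin} if it is contained in a countable union of analytic submanifolds of codimension at least two. Analytic always means real analytic. Thinness is a local property.

\begin{lemma}\label{lem:thin}
{\rm(i)} On a connected analytic manifold, the zero set of an analytic function $a\not\equiv0$ is contained in a countable union of analytic hypersurfaces.

{\rm(ii)} Let $K\subset\R^n$ be compact and thin, and let $\delta>0$. There is a smooth $\eta:\R^n\to[0,1]$ which vanishes near $K$ and satisfies $\|1-\eta\|_{H^1}\le\delta$.
\end{lemma}

\begin{proof}
(i) In a chart, each zero of $a$ lies in one of the hypersurfaces $\{\partial^\beta a=0,\ \nabla\partial^\beta a\ne0\}$, since $a$ vanishes there to finite order.

(ii) Cover $K$ by countably many compact sets $K_l$, each contained in $\{y=0\}$ for some chart $(y,y')\in\R^2\times\R^{n-2}$. Consider the function of $y$ which equals $1$ for $|y|\le r^2$, equals $\log(r/|y|)/\log(1/r)$ for $r^2\le|y|\le r$, and vanishes for $|y|\ge r$. It tends to $0$ in $H^1(\R^2)$ as $r\to0$. So there are $u_l\in C_c^\infty(\R^n;[0,1])$, equal to $1$ on an open neighbourhood of $K_l$, with $\|u_l\|_{H^1}\le2^{-l}\delta$. Finitely many of these neighbourhoods cover $K$. Take for $\eta$ the product of the corresponding functions $1-u_l$.
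\end{proof}

The next lemma will serve for all our localizations in energy.

\begin{lemma}[Energy localization]\label{lem:energy}
Let $B$ be selfadjoint and bounded below, let $\Pi=\one_{B\le E}$, and let $Q$ be a bounded operator with values in a Hilbert space. Assume that $E'>E$ and
\[
\re\langle Qu,QBu\rangle\ge E'\|Qu\|^2-\delta\|u\|^2\qquad\forall\,u\in\Ran\Pi .
\]
Then $\|Q\Pi\|^2\le\delta/(E'-E)$.
\end{lemma}

\begin{proof}
On $\Ran\Pi$ the operator $B$ is bounded. With $G=\Pi Q^*Q\Pi$, the hypothesis reads $\re\langle Gu,(E'-B)u\rangle\le\delta\|u\|^2$. Apply it to unit vectors $u_k\in\Ran\Pi$ such that $Gu_k-\|G\|u_k\to0$.
\end{proof}

\section{The manifold of electronic levels}

In this section we construct $\cM$, $\cE$ and $h_\e$. We begin with matrices and then reduce $V(x)$ to that case.

\subsection{Resolution of the crossings}

\begin{lemma}[Diagonalization outside a thin set]\label{lem:matrix}
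Let $A(x)$ be a Hermitian $k\times k$ matrix, analytic on an open subset of $\R^n$. The points near which $A$ cannot be diagonalized by an analytic unitary matrix form a thin set.
\end{lemma}

\begin{proof}
Call these points bad. We use induction on $k$; the case $k=1$ is trivial.

Suppose first that $A(x_0)$ is not a multiple of the identity. Near $x_0$, the Riesz projections split $A$ analytically into two smaller Hermitian blocks. By induction the bad set is thin near $x_0$.

In general we may assume that the domain is connected, that $A$ is traceless, and that $A\not\equiv0$. Only the set $\{A=0\}$ remains to be considered. By Lemma~\ref{lem:thin}(i) it is covered by countably many hypersurfaces $Y$, each of the form $\{y_1=0\}$ in a box of analytic coordinates. In this box write $A=y_1^lA'$, where $l\ge0$ and $A'$ is analytic and not identically zero on $Y$. The matrix $A'$ is Hermitian and traceless. Its zeros on $Y$ form a thin set, again by Lemma~\ref{lem:thin}(i). At any other point of $Y$, the matrix $A'$ is not a multiple of the identity. By the first case, the bad set of $A'$ is thin near that point. Finally, a unitary matrix which diagonalizes $A'$ also diagonalizes $A$.
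\end{proof}

\begin{definition}[Regular points]\label{def:reg}
A point of $\cD$ is \emph{regular} if it has a neighbourhood $B\times I\subset\{\mu<\Sigma(x)\}$, with $B$ an open ball and $I$ an open interval, such that for $x\in B$ the range of $\one_I(V(x))$ has an orthonormal basis $e_1(x),\dots,e_k(x)$ with the following properties:
\begin{itemize}
\item[(i)] $V(x)e_a(x)=\lambda_a(x)e_a(x)$, with $\lambda_a$ analytic;
\item[(ii)] $e_a\in C^l(B;\cH^{2-l})$ for $l=0,1,2$;
\item[(iii)] the functions $\langle e_a,\partial_je_b\rangle$ are analytic.
\end{itemize}
The regular points form a relatively open subset $\cD_{\rm reg}$ of $\cD$. We denote by $\Gamma$ the projection of $\cD\setminus\cD_{\rm reg}$ on $\R^n$.
\end{definition}

\begin{theorem}[Resolution in codimension one]\label{thm:thin}
The set $\Gamma$ is thin.
\end{theorem}

\begin{proof}
Fix $(x^0,\mu_0)\in\cD$. Following \cite{Hu}, choose $f_\alpha\in C_c^\infty(\R^3)$ with $f_\alpha(x^0_\beta)=\delta_{\alpha\beta}$ and set
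\[
F_x(r)=r+\sum_\alpha f_\alpha(r)(x_\alpha-x_\alpha^0).
\]
For $x$ near $x^0$ this is a diffeomorphism of $\R^3$, and $F_x(x^0_\alpha)=x_\alpha$. Define a unitary operator on $\cH$ by
\[
(T_xu)(r_1,\dots,r_N)=u(F_x(r_1),\dots,F_x(r_N))\prod_i\det DF_x(r_i)^{1/2}.
\]
The coefficients of the kinetic part of $\tilde V(x)=T_xV(x)T_x^{-1}$ are analytic in $x$, with values in bounded functions. The electronic Coulomb terms have the form
\[
\frac1{|F_x(r)-F_x(r')|}=\frac1{|r-r'|}\,\Bigl|\frac{r-r'}{|r-r'|}+\sum_\alpha\frac{f_\alpha(r)-f_\alpha(r')}{|r-r'|}(x_\alpha-x_\alpha^0)\Bigr|^{-1},
\]
with $r=r_i$, and $r'=r_j$ or $r'=x^0_\beta$. The last factor is also analytic in $x$ with values in bounded functions. By Hardy's inequality, $\tilde V(x):\cH^2\to\cH$ is analytic in $x$.

Let $I$ be a small interval around $\mu_0$. For $x$ near $x^0$, the Riesz projection $\one_I(\tilde V(x))$ has constant finite rank and is analytic with values in the bounded operators from $\cH$ to $\cH^2$. Its range has an analytic orthonormal frame, in which $\tilde V(x)$ is an analytic Hermitian matrix. By Lemma~\ref{lem:matrix}, near every $x$ outside a thin set there is an analytic orthonormal frame $\tilde e_a\in\cH^2$ of eigenvectors, with analytic eigenvalues.

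Put $e_a=T_x^{-1}\tilde e_a$. The operators $T_x^{-1}$ are strongly continuous in $x$ on each $\cH^l$. Moreover $\partial_jT_x^{-1}=T_x^{-1}L_j(x)$, where $L_j$ is a first order differential operator whose coefficients are smooth in $r$, bounded with their derivatives, and analytic in $x$. This gives (ii) in Definition~\ref{def:reg}. It also gives (iii), because $\langle e_a,\partial_je_b\rangle=\langle\tilde e_a,(\partial_j+L_j)\tilde e_b\rangle$. We conclude by covering $\cD$ with countably many such neighbourhoods.
\end{proof}

\subsection{The manifold and the bundle}

\begin{definition}[Manifold of levels]
We denote by $\cM$ the set of pairs $m=(x,\ell)$, where $\ell$ is the germ at $x\in B$ of one of the functions $\lambda_a$ in Definition~\ref{def:reg}. We set $\pi(m)=x$ and $\lambda(m)=\ell(x)$.
\end{definition}

Each function $\lambda_a$ defines a section of $\pi$ over $B$, and we take these sections as charts. The identity theorem shows that $\cM$ is Hausdorff.

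Suppose that $(\pi(m),\lambda(m))$ lies in a neighbourhood $B\times I$ as above. Then $\prod_a(\ell-\lambda_a)=0$ near $\pi(m)$, so $\ell$ is the germ of one of the $\lambda_a$. It follows that $\cM$ has a countable atlas, and that
\begin{equation}\label{eq:proper}
(\pi,\lambda):\cM\to\cD_{\rm reg}\quad\text{is proper and onto.}
\end{equation}
We pull back the Euclidean metric and Lebesgue measure by $\pi$. The manifold $\cM$ may be disconnected and incomplete. Functions on $\R^n$ are regarded as functions on $\cM$.

Let $\cE_m$ be the span of those $e_a(x)$ for which $\lambda_a$ has germ $\ell$, and let $P(m)$ be the orthogonal projection on $\cE_m$. The \emph{crossing set} is
\[
\cX=\bigl\{m\in\cM:\ \cE_m\neq\ker\bigl(V(\pi m)-\lambda(m)\bigr)\bigr\}.
\]
In a chart, it is a finite union of zero sets of nonzero analytic functions $\lambda_a-\lambda_b$. Hence it is closed and negligible. In particular $P$ is the continuous extension of the full eigenprojection from a dense set, and does not depend on the choice of the frame. It is of class $C^2$ in operator norm.

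The connection on $\cE$ is $\nabla_j=P\partial_j$. In a frame as above it has the analytic matrices $A_j=(\langle e_a,\partial_je_b\rangle)$. The transition matrix $g$ between two frames solves $\partial_jg=gA_j'-A_jg$, and is therefore smooth. Thus $\cE$ is a smooth Hermitian bundle, of finite rank on each component of $\cM$, with a smooth unitary connection.

\subsection{The Born--Oppenheimer Hamiltonian}

By \eqref{eq:lower}, $\lambda$ is bounded below. We define $h_\e$ as the Friedrichs extension of \eqref{eq:h} from $C_c^\infty(\cM;\cE)$. Its domain contains the compactly supported $H^2$ sections.

For $F:\cM\to\cH$ we write $\pi_*F(x)=\sum_{\pi(m)=x}F(m)$. If $F$ is supported in a compact set $K$, then $\|\pi_*F\|\le C_K\|F\|$ in $L^2$. Distinct fibres of $\cE$ over the same $x$ are orthogonal. Hence $\pi_*$ defines an isometry
\[
\cJ:L^2(\cM;\cE)\to L^2(\R^n;\cH),\qquad(\cJ^*\Psi)(m)=P(m)\Psi(\pi m).
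\]
Since $\Gamma$ is negligible,
\begin{equation}\label{eq:JJ}
\cJ g(\lambda)\cJ^*=g(V(x))\qquad\text{for bounded Borel $g$ vanishing on }[\Sigma_*,\infty).
\end{equation}
The coupling between the levels is described by the continuous sections $K_j=(\partial_jP)|_\cE$ of ${\rm Hom}(\cE,\cH)$. Differentiating $P^2=P$ gives $PK_j=0$.

\begin{lemma}[Intertwining]\label{lem:inter}
{\rm(i)} If $u$ is an $H^2$ section supported in a compact set $K$, then $\cJ u\in D(H_\e)$ and
\[
\Bigl\|H_\e\cJ u-\cJ h_\e u+\e\sum_j\pi_*(K_j\,\e\nabla_ju)\Bigr\|\le C_K\e^2\|u\|.
\]
{\rm(ii)} If $\zeta\in C_c^\infty(\cM)$ and $\Psi\in D(H_\e)$, then $\zeta\cJ^*\Psi\in D(h_\e)$ and
\[
\|h_\e\zeta\cJ^*\Psi-\zeta\cJ^*H_\e\Psi\|\le C_\zeta\,\e\,(\|\Psi\|+\|\e\nabla_x\Psi\|).
\]
\end{lemma}

\begin{proof}
The assertions on the domains follow from Definition~\ref{def:reg}(ii). For (i), we have $Vu=\lambda u$ and $\partial_ju=\nabla_ju+(\partial_jP)u$. Differentiating once more,
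\[
\partial_j^2u=\nabla_j^2u+2K_j\nabla_ju+\bigl(\partial_j^2P+(\partial_jP)^2\bigr)u,
\]
and it suffices to sum over $j$ and over the sheets.

For (ii), the components of $\cJ^*\Psi$ in a frame are $c_a=\langle e_a,\Psi\rangle$, and $\langle e_a,V\Psi\rangle=\lambda c_a$. Expand $\e^2\nabla^*\nabla(\zeta\cJ^*\Psi)$ by the Leibniz rule. The terms in which both derivatives fall on $\Psi$ cancel with those of $\zeta\cJ^*H_\e\Psi$. All other terms are bounded by the right hand side.
\end{proof}

\section{Existence of the classical flow}\label{sec:flow}

In this section $U$ is smooth. Let $\Phi_t$ be the local flow of \eqref{eq:newton} on $T^*\cM=\cM\times\R^n$, and write $\Phi_t(z)=(m_t,p_t)$, $x_t=\pi(m_t)$. It preserves the measure $dm\,dp$ and the energy $\frac12|p|^2+\lambda+U$.

\begin{definition}[Good trajectories]
We denote by $\mathcal O_T$ the open set of points whose trajectory is defined on $[-T,T]$. We denote by $\mathcal G_T$ the subset on which $\{t\in[-T,T]:m_t\in\cX\}$ is negligible.
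\end{definition}

\begin{theorem}[Existence of the flow]\label{thm:flow}
For almost every $z\in T^*\cM$ the following holds. The trajectory of $z$ spends zero time in $\cX$. If it ceases to exist at a finite time, then $\Sigma(x_t)-\lambda(m_t)\to0$ at that time. In particular, almost every point with energy below $\Sigma_*$ belongs to $\mathcal G_T$ for all $T$.
\end{theorem}

\begin{proof}
The first assertion follows from Fubini's theorem, because $\cX$ is negligible and the flow preserves the measure.

Next we note that $|\nabla\lambda|$ is bounded over compact subsets of $\R^n\setminus S$. Indeed, over such a set $\lambda<\Sigma$ is bounded, so the normalized eigenvectors are bounded in $\cH^1$. The bound then follows from \eqref{eq:lip} and
\[
(\lambda_a(x)-\lambda_a(x'))\langle e_a(x),e_a(x')\rangle=\langle e_a(x),(V(x)-V(x'))e_a(x')\rangle .
\]

Suppose that the forward life time $T_+$ is finite; negative times are treated in the same way. By \eqref{eq:lower} and conservation of energy, $p_t$ and $U_s(x_t)$ are bounded. Hence $x_t\to x_*\notin S$ and $\lambda(m_t)\to\mu_*\le\Sigma(x_*)$ as $t\to T_+$. If $\mu_*<\Sigma(x_*)$, then $(x_*,\mu_*)\in\cD$. This point is not regular, since otherwise \eqref{eq:proper} would confine the trajectory to a compact set. So $x_*\in\Gamma$.

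By Theorem~\ref{thm:thin}, it suffices to show that the following set $A$ is negligible. Fix an integer $j$ and a compact piece $K\subset\R^n\setminus S$ of a submanifold of codimension at least two. Let $A$ consist of the points such that
\[
1/j\le T_+\le j,\qquad\sup_{0\le t<T_+}|p_t|\le j,\qquad x_*\in K,\qquad\mu_*\le\Sigma(x_*)-2/j .
\]
For small $r$, every trajectory issued from $A$ lies, during the time interval $[T_+-r/j,T_+)$, in
\[
Q_r=\{(m,p):\ {\rm dist}(\pi m,K)\le r,\ \lambda(m)\le\Sigma(\pi m)-1/j,\ |p|\le j\}.
\]
The number of sheets involved is bounded, so $|Q_r|\le Cr^2$. By invariance of the measure, $|A|\,r/j\le j|Q_r|$. Letting $r\to0$ gives $|A|=0$.

The last assertion follows because $\lambda(m_t)$ never exceeds the energy.
\end{proof}

We shall also need Egorov's theorem for $h_\e$. For $b\in C_c^\infty(T^*\cM;{\rm End}\,\cE)$, let $\Op(b)$ be a semiclassical quantization, defined in local frames with a compactly supported kernel; we use the standard calculus of \cite{Zw}. If $\supp b\subset\mathcal O_T$, let $b_t$ be obtained from $b$ by parallel transport along $\Phi_t$. For scalar $b$ this means $b_t=b\circ\Phi_{-t}$. Then
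\begin{equation}\label{eq:egorov}
\sup_{|t|\le T}\bigl\|e^{-ith_\e/\e}\Op(b)e^{ith_\e/\e}-\Op(b_t)\bigr\|=O(\e).
\end{equation}
The incompleteness of $\cM$ plays no role here, since all the $b_t$ are supported in one compact set. Indeed, in a frame $h_\e$ has symbol $\frac12|p|^2+\lambda+U-i\e\sum_jp_jA_j+O(\e^2)$. Hence $\partial_t\Op(b_t)+\frac i\e[h_\e,\Op(b_t)]=O(\e)$ in operator norm, and integration in time gives \eqref{eq:egorov}.

\section{Estimates on the solutions and on the error terms}

We return to a Lipschitz potential $U$, and write $\varphi_t=e^{-ith_\e/\e}\varphi_0$. The estimates of this section are deterministic.

\subsection{A priori estimates}

\noindent{\bf Kinetic energy.} Since $V$ and $\lambda$ are bounded below,
\begin{equation}\label{eq:kin}
\|\e\nabla_x\one_{H_\e\le E}\|+\|\e\nabla\one_{h_\e\le E}\|\le C_E .
\end{equation}

\noindent{\bf Local regularity.} Since $U$ is Lipschitz, interior elliptic estimates give, for compact $K\subset\cM$,
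\begin{equation}\label{eq:ell}
\sum_{|\beta|\le3}\|(\e\nabla)^\beta u\|_{L^2(K)}\le C_K(\|u\|+\|h_\e^2u\|).
\end{equation}

\noindent{\bf Localization.} For real $\theta\in C_c^\infty(\cM)$ and $u\in D(h_\e)$, an integration by parts gives
\begin{equation}\label{eq:ims}
\frac12\|\e\nabla(\theta u)\|^2+\int(\lambda+U)\theta^2|u|^2=\re\langle\theta u,\theta h_\e u\rangle+\frac{\e^2}2\bigl\||\nabla\theta|u\bigr\|^2 .
\end{equation}
Therefore, with $C$ independent of $\theta$,
\begin{equation}\label{eq:cacc}
\|\theta\,\e\nabla u\|^2\le C\|\theta u\|\bigl(\|\theta u\|+\|\theta h_\e u\|\bigr)+C_\theta\e^2\|u\|^2 .
\end{equation}

\begin{lemma}[Forbidden regions]\label{lem:forb}
Let $E<E'$. As $\e\to0$, the following operators tend to zero in norm:
\begin{itemize}
\item[(i)] $\theta\,\e\nabla\,\one_{h_\e\le E}$, for real $\theta\in C_c^\infty(\cM)$ supported in $\{\lambda\ge E'\}$;
\item[(ii)] $\one_{h_\e>E'}\,\zeta\cJ^*\,\one_{H_\e\le E}$, for $\zeta\in C_c^\infty(\cM)$;
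\item[(iii)] $(1-g(V))\one_{H_\e\le E}$, for real $g\in C^\infty(\R)$ equal to $1$ on $(-\infty,E']$ and to $0$ near $+\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:energy} three times. For (i), take $Q=\theta$ and $B=h_\e$. The hypothesis holds with $\delta=O(\e^2)$ by \eqref{eq:ims}, and then \eqref{eq:cacc} applies.

For (ii), take $Q=\one_{h_\e>E'}\zeta\cJ^*$ and $B=H_\e$. For $\Psi\in\Ran\one_{H_\e\le E}$, Lemma~\ref{lem:inter}(ii) and \eqref{eq:kin} give
\[
\re\langle Q\Psi,QH_\e\Psi\rangle\ge\langle Q\Psi,h_\e Q\Psi\rangle-C\e\|\Psi\|^2\ge E'\|Q\Psi\|^2-C\e\|\Psi\|^2 .
\]

For (iii), take $Q=1-g(V(x))$. It is Lipschitz in $x$ and commutes with $V(x)$, and $V\ge E'$ on its range. For the same $\Psi$,
\begin{align*}
\re\langle Q\Psi,QH_\e\Psi\rangle&=\frac{\e^2}2\re\langle\nabla_x(Q^2\Psi),\nabla_x\Psi\rangle+\langle Q\Psi,(V+U)Q\Psi\rangle\\
&\ge E'\|Q\Psi\|^2-C\e\|\Psi\|^2.\qedhere
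\end{align*}
\end{proof}

\subsection{Comparison of the two evolutions}

\begin{proposition}[Error estimate]\label{prop:compare}
Let $\zeta,\theta\in C_c^\infty(\cM;[0,1])$, with $\theta=1$ near $\cX\cap\supp\zeta$. Let $T,\Lambda>0$. If $\|\varphi_0\|+\|h_\e^2\varphi_0\|\le\Lambda$, then
\begin{multline}\label{eq:compare}
\sup_{|t|\le T}\|e^{-itH_\e/\e}\cJ\varphi_0-\cJ\varphi_t\|\le2\|(1-\zeta)\varphi_0\|\\
+\int_{-T}^T\Bigl(2\|\nabla\zeta\cdot\e\nabla\varphi_t\|+C_\zeta\|\theta\,\e\nabla\varphi_t\|\Bigr)dt+o(1).
\end{multline}
Here $C_\zeta$ does not depend on $\theta$, and $o(1)$ tends to zero with $\e$, uniformly in $\varphi_0$.
\end{proposition}

\begin{proof}
Fix a compact neighbourhood $K$ of $\supp\zeta$, and let $\delta>0$. We first construct smooth sections $G_j$ of ${\rm Hom}(\cE,\cH^2)$, supported in $K$, such that
\begin{equation}\label{eq:G}
\|F_j-(V-\lambda)G_j\|\le\delta\quad\text{on }\cM,\qquad\text{where }F_j=(1-\theta)\zeta K_j .
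\end{equation}
Let $m_0\in\supp F_j$. Then $m_0\notin\cX$, so at this point $V-\lambda$ maps $\cH^2$ onto $\cE_{m_0}^\perp$. Since $PK_j=0$, there are $v_a\in\cH^2$ such that $(V-\lambda)v_a=F_je_a$ at $m_0$, where $(e_a)$ is a local frame of $\cE$. By continuity, the section $e_a(m)\mapsto v_a$ satisfies \eqref{eq:G} near $m_0$. We glue finitely many such sections by nonnegative functions supported in $K$, whose sum is at most $1$ and equals $1$ on $\supp F_j$.

Now set
\[
\Theta_t=\cJ(\zeta\varphi_t)+\e\sum_j\pi_*(G_j\,\e\nabla_j\varphi_t).
\]
By \eqref{eq:ell}, $\Theta_t$ is continuous in $t$ with values in $D(H_\e)$, and it is $C^1$ with values in $L^2$. Below, remainders are measured in $L^2$ and estimated by \eqref{eq:ell}; their constants may depend on $\delta$. We have
\begin{equation}\label{eq:zeta}
(i\e\partial_t-h_\e)(\zeta\varphi_t)=\e\,\nabla\zeta\cdot\e\nabla\varphi_t+O(\e^2).
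\end{equation}
So Lemma~\ref{lem:inter}(i) gives
\[
(i\e\partial_t-H_\e)\cJ(\zeta\varphi_t)=\e\cJ(\nabla\zeta\cdot\e\nabla\varphi_t)+\e\sum_j\pi_*(\zeta K_j\,\e\nabla_j\varphi_t)+O(\e^2).
\]
The commutator of $\e\nabla_j$ with the differential expression $h_\e$ involves only $\e\partial_j(\lambda+U)$ and curvature terms. Hence $(i\e\partial_t-h_\e)\e\nabla_j\varphi_t=O(\e)$ on $K$. Each derivative which falls on $G_j$ also brings a factor $\e$, and therefore
\[
(i\e\partial_t-H_\e)\pi_*(G_j\,\e\nabla_j\varphi_t)=-\pi_*\bigl((V-\lambda)G_j\,\e\nabla_j\varphi_t\bigr)+O(\e).
\]
Adding these identities and using \eqref{eq:G}, we obtain
\[
\frac1\e\|(i\e\partial_t-H_\e)\Theta_t\|\le\|\nabla\zeta\cdot\e\nabla\varphi_t\|+C_\zeta\|\theta\,\e\nabla\varphi_t\|+C\delta+C_\delta\e,
\]
with $C$ independent of $\delta$. By Duhamel's formula, the time integral of the right hand side bounds $\|e^{-itH_\e/\e}\Theta_0-\Theta_t\|$.

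Moreover $\|\Theta_t-\cJ\varphi_t\|\le\|(1-\zeta)\varphi_t\|+C_\delta\e$. Duhamel's formula for $h_\e$, together with \eqref{eq:zeta}, gives
\[
\|(1-\zeta)\varphi_t\|\le\|(1-\zeta)\varphi_0\|+\int_{-T}^T\|\nabla\zeta\cdot\e\nabla\varphi_s\|\,ds+C\e .
\]
Since $\delta$ is arbitrary, \eqref{eq:compare} follows.
\end{proof}

\section{$L^\infty$-estimates on averages}

We now use the operator inequality to control the terms in \eqref{eq:compare}. All families are measurable in $w$. We use repeatedly that $\E\rho^{u_w}\le A$ implies $\E\|Qu_w\|^2\le{\rm Tr}(QAQ^*)$.

\begin{proposition}[Bounded mean density]\label{prop:density}
Let $\varphi_{0,w}\in\Ran\one_{h_\e\le E}$ satisfy $\|\varphi_{0,w}\|\le1$ and $\E\rho^{\varphi_{0,w}}\le C_0\e^n{\rm Id}$. Then, for all $t$ and all real $\theta\in C_c^\infty(\cM)$,
\[
\E\|\theta\,\e\nabla\varphi_{t,w}\|^2\le C\int_\cM\theta^2\rk\cE\,dm+C_\theta\e^2,
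\]
where $C$ does not depend on $\theta$ or $t$.
\end{proposition}

\begin{proof}
Let $\Pi=\one_{h_\e\le E}$. We have $\E\rho^{\varphi_{0,w}}\le C_0\e^n\Pi$, and the evolution preserves this inequality. Since $h_\e$ is bounded below, both $\E\rho^{\varphi_{t,w}}$ and $\E\rho^{h_\e\varphi_{t,w}}$ are at most $C\e^ne^{-h_\e}$. In view of \eqref{eq:cacc}, it remains to prove the Hilbert--Schmidt bound
\begin{equation}\label{eq:HS}
\|\theta e^{-h_\e/2}\|_{\rm HS}^2\le C\e^{-n}\int\theta^2\rk\cE\,dm .
\end{equation}
Let $k_s(m,m')$ be the kernel of $e^{s\Delta}$, for the Friedrichs realization of the scalar Laplacian on $\cM$. This is the minimal heat kernel, and $\int k_s(m,m')\,dm'\le1$. The Kato--Simon inequality holds for Friedrichs realizations on arbitrary Riemannian manifolds \cite[Chapter VII]{Gu}. It bounds the norm of the kernel of $e^{-h_\e/2}$ by $e^{-\inf(\lambda+U)/2}k_{\e^2/4}$.

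For $0\le f\in C_c^\infty(\cM)$, the function $(e^{s\Delta_{\R^n}}\pi_*f)\circ\pi$ is a nonnegative solution of the heat equation on $\cM$, with initial value at least $f$. By minimality it dominates $e^{s\Delta}f$. Hence $k_s\le(4\pi s)^{-n/2}$, and $\int k_{\e^2/4}(m,m')^2dm'\le C\e^{-n}$. This proves \eqref{eq:HS}.
\end{proof}

\begin{lemma}[Non-concentration of the data]\label{lem:data}
Let $\Psi_w\in\Ran\one_{H_\e\le E}$ satisfy $\|\Psi_w\|\le1$ and \eqref{eq:op}. Let $F(x)$ be a measurable family of operators on $\cH$ with $\|F(x)\|\le1$. Then, for every $R>0$,
\[
\E\|F\Psi_w\|^2\le CR^n\int_{\R^n}\|F(x)\|_{\rm HS}^2\,dx+CR^{-2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:kin}, $\|\one_{|\e D_x|>R}\Psi_w\|\le C/R$. For the remaining part use \eqref{eq:op} and
\[
\|F\one_{|\e D_x|\le R}\|_{\rm HS}^2=(2\pi\e)^{-n}|B_R|\int\|F(x)\|^2_{\rm HS}\,dx.\qedhere
\]
\end{proof}

\section{Main convergence results}

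\subsection{Approximation in norm}

Let $\Psi^\e_{0,w}\in L^2(\R^n;\cH)$ be unit vectors. Besides \eqref{eq:op}, we assume that
\begin{gather}
\lim_{\e\to0}\E\|\one_{H_\e>E}\Psi^\e_{0,w}\|^2=0\qquad\text{for some }E<\Sigma_*,\label{eq:A2}\\
\lim_{L\to\infty}\limsup_{\e\to0}\E\|\one_{|x|>L}\Psi^\e_{0,w}\|^2=0.\label{eq:A3}
\end{gather}

\begin{example}\label{ex}
Let $a\in C_c^\infty(\R^n)$ with $\|a\|=1$, and set
\begin{equation}\label{eq:packet}
g^\e_{y,q}(x)=\e^{-n/4}a\Bigl(\frac{x-y}{\sqrt\e}\Bigr)e^{iq\cdot x/\e}.
\end{equation}
Let $w=(y,q)$ have a bounded probability density $f$, and let $\Psi^\e_{0,w}=g^\e_w\otimes\chi_w$ with unit vectors $\chi_w\in\cH$. For $\Psi\in L^2(\R^n;\cH)$, Plancherel's theorem gives
\[
\E|\langle\Psi^\e_{0,w},\Psi\rangle|^2\le\|f\|_\infty\int\Bigl\|\int\overline{g^\e_w(x)}\Psi(x)\,dx\Bigr\|_\cH^2dw=\|f\|_\infty(2\pi\e)^n\|\Psi\|^2 .
\]
So \eqref{eq:op} holds, and \eqref{eq:A3} is clear. Suppose that $V(y)\chi_w=\mu_w\chi_w$, and that $E_w=\frac12|q|^2+\mu_w+U(y)<E$ almost surely. Then $\|(H_\e-E_w)\Psi^\e_{0,w}\|\to0$, and \eqref{eq:A2} follows by dominated convergence.
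\end{example}

\begin{theorem}[Born--Oppenheimer approximation]\label{thm:main}
Let $V$ be given by \eqref{eq:V}, with arbitrary $M$, $N$, charges and masses. Let $U\ge0$ be bounded and Lipschitz. Under assumptions \eqref{eq:op}, \eqref{eq:A2} and \eqref{eq:A3}, the convergence \eqref{eq:main} holds.
\end{theorem}

\begin{proof}
We drop the indices $\e$ and $w$ from the data, and write $[u]=\limsup_{\e\to0}(\E\|u\|^2)^{1/2}$. Fix $E<E_1<E_2<E_3<\Sigma_*$, and set
\[
\Psi'=\one_{H_\e\le E}\Psi_0,\qquad\varphi_0=\one_{h_\e\le E_1}\cJ^*\Psi'.
\]
Both families satisfy the operator inequality, and $[\Psi_0-\Psi']=0$. We let $0<\delta<1$ and check that each term in \eqref{eq:compare} is $O(\delta)$ in mean. Constants denoted by $C$ do not depend on $\delta$.

\smallskip\noindent
(i) (choice of the cut-off). Let $g\in C^\infty(\R;[0,1])$ equal $1$ on $(-\infty,E_2]$ and $0$ on $[E_3,\infty)$. By \eqref{eq:A3} there is $L\ge1/\delta$ such that $[\one_{|x|>L}\Psi']\le\delta$. Let $\beta\in C_c^\infty(B_{2L};[0,1])$ equal $1$ on $B_L$, with $|\nabla\beta|\le2/L$.

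By \eqref{eq:lower} and $E_3<\Sigma_*$, the set $\{(x,\mu)\in\cD:|x|\le2L,\ \mu\le E_3\}$ is compact. Thus
\[
k_L=1+\sup_{|x|\le2L}\rk\one_{V(x)\le E_3}<\infty .
\]
The nonregular points of this set project onto a compact subset of $\Gamma$. By Theorem~\ref{thm:thin} and Lemma~\ref{lem:thin}(ii), there is a smooth $\eta:\R^n\to[0,1]$ which vanishes near that subset and satisfies
\begin{equation}\label{eq:eta}
k_L\|1-\eta\|_{H^1}^2\le\delta^{n+2}.
\end{equation}
We set $\zeta=g(\lambda)\beta\eta$. By \eqref{eq:proper}, it has compact support in $\cM$.

\smallskip\noindent
(ii) (initial data). By \eqref{eq:JJ},
\[
{\rm Id}-\cJ\zeta\cJ^*=(1-g(V))+(1-\beta)g(V)+(1-\eta)\beta g(V).
\]
Apply this identity to $\Psi'$. The first term tends to zero by Lemma~\ref{lem:forb}(iii). The second is controlled by the choice of $L$. For the third we use Lemma~\ref{lem:data} with $R=1/\delta$, and \eqref{eq:eta}. We obtain
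\[
[\Psi'-\cJ\zeta\cJ^*\Psi']\le C\delta,\qquad\text{and hence}\qquad[(1-\zeta)\cJ^*\Psi']\le C\delta .
\]
Lemma~\ref{lem:forb}(ii) now gives $[\cJ^*\Psi'-\varphi_0]=[\one_{h_\e>E_1}\cJ^*\Psi']\le C\delta$. Therefore
\begin{equation}\label{eq:init}
[\Psi_0-\cJ\varphi_0]+[(1-\zeta)\varphi_0]\le C\delta .
\end{equation}

\smallskip\noindent
(iii) (flux through the cut-off). We have
\[
\partial_j\zeta=g'(\lambda)(\partial_j\lambda)\beta\eta+g(\lambda)\eta\,\partial_j\beta+g(\lambda)\beta\,\partial_j\eta .
\]
All three terms belong to $C_c^\infty(\cM)$. We multiply them by $\e\nabla\varphi_t$. The first is supported in $\{\lambda\ge E_2\}$, so its contribution tends to zero by Lemma~\ref{lem:forb}(i). The second contributes at most $C/L$, by \eqref{eq:kin}. For the third, which surrounds the unresolved crossings, we use Proposition~\ref{prop:density} and
\[
\int_\cM\bigl(g(\lambda)\beta\,\partial_j\eta\bigr)^2\rk\cE\,dm\le k_L\|\nabla\eta\|_{L^2}^2\le\delta^2 .
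\]
All these bounds are uniform in $t$. Hence
\[
\limsup_{\e\to0}\E\int_{-T}^T\|\nabla\zeta\cdot\e\nabla\varphi_t\|\,dt\le CT\delta .
\]

\smallskip\noindent
(iv) (resolved crossings). The set $\cX\cap\supp\zeta$ is compact and negligible. So the function $\theta$ in Proposition~\ref{prop:compare} can be chosen with $\int\theta^2\rk\cE\,dm\le\delta^2/(1+C_\zeta)^2$. By Proposition~\ref{prop:density},
\[
\limsup_{\e\to0}\E\int_{-T}^TC_\zeta\|\theta\,\e\nabla\varphi_t\|\,dt\le CT\delta .
\]

\smallskip\noindent
(v) (conclusion). The norm in \eqref{eq:main} is at most
\[
2\|\Psi_0-\cJ\varphi_0\|+\|e^{-itH_\e/\e}\cJ\varphi_0-\cJ\varphi_t\| .
\]
The quantity $\|\varphi_0\|+\|h_\e^2\varphi_0\|$ is bounded uniformly in $\e$ and $w$, so Proposition~\ref{prop:compare} applies. By \eqref{eq:init}, (iii) and (iv), the upper limit in \eqref{eq:main} is at most $C(1+T)\delta$. Since $\delta$ is arbitrary, the proof is complete.
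\end{proof}

\subsection{Classical molecular dynamics}

Assume now that $U$ is also smooth. We say that $\varphi^\e\in L^2(\cM;\cE)$ has Wigner measure $\nu$ if $\langle\varphi^\e,\Op(b)\varphi^\e\rangle\to\int b\,d\nu$ for all scalar $b\in C_c^\infty(T^*\cM)$. We write $b^w$ for the Weyl quantization of $b\in C_c^\infty(\R^{2n})$, acting on the variable $x$. The next statement involves no averaging and no restriction on the energy.

\begin{theorem}[Classical limit]\label{thm:classical}
Let $\varphi_0^\e$ be unit vectors whose Wigner measure $\nu$ is a probability measure concentrated on $\mathcal G_T$. Let $\Psi^\e_t=e^{-itH_\e/\e}\cJ\varphi^\e_0$. Then, uniformly for $|t|\le T$,
\[
\|\Psi^\e_t-\cJ\varphi^\e_t\|\to0,\qquad\langle\Psi^\e_t,b^w\Psi^\e_t\rangle\to\int b(x_t,p_t)\,d\nu\quad\forall\,b\in C_c^\infty(\R^{2n}).
\]
In particular, this holds for every $T$ if $\nu$ is absolutely continuous and concentrated on energies below $\Sigma_*$.
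\end{theorem}

\begin{proof}
Given $\delta>0$, choose $c\in C_c^\infty(\mathcal O_T;[0,1])$ with $\int(1-c)^2d\nu\le\delta^2$, and put $u_0=\Op(c)\varphi^\e_0$. Then $\limsup_\e\|\varphi_0^\e-u_0\|\le\delta$, and $\|h_\e^2u_0\|$ is bounded. Let $u_t=e^{-ith_\e/\e}u_0$. By \eqref{eq:egorov}, $u_t=\Op(c_t)\varphi^\e_t+O(\e)$. A second application of \eqref{eq:egorov} shows that, uniformly for $|t|\le T$,
\begin{equation}\label{eq:push}
\langle u_t,\Op(b)u_t\rangle\to\int(b\circ\Phi_t)\,c^2\,d\nu\qquad\forall\,b\in C_c^\infty(T^*\cM).
\end{equation}

We apply Proposition~\ref{prop:compare} to $u_0$, with $\zeta=1$ near the projection on $\cM$ of the compact set $\bigcup_{|t|\le T}\supp c_t$. Then $(1-\zeta)u_t$ and $(\partial_j\zeta)u_t$ tend to zero, uniformly in $t$. By \eqref{eq:cacc}, so does $\nabla\zeta\cdot\e\nabla u_t$. Next, \eqref{eq:cacc} and \eqref{eq:push} give
\[
\limsup_{\e\to0}\|\theta\,\e\nabla u_t\|^2\le C\Bigl(\int\theta(m_t)^2c^2\,d\nu\Bigr)^{1/2},
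\]
with $C$ independent of $\theta$. Let $\theta$ decrease to the indicator function of $\cX\cap\supp\zeta$. Since $\nu$ is concentrated on $\mathcal G_T$, the right hand side tends to zero for almost every $t$. By dominated convergence, $\sup_{|t|\le T}\|e^{-itH_\e/\e}\cJ u_0-\cJ u_t\|\to0$. Letting $\delta\to0$ proves the first assertion.

For the second, note that the commutator of $b^w$ with a bounded Lipschitz $\cH$-valued function of $x$ is $O(\e)$. Applying this to the local frames, we get
\[
b^w\cJ\zeta=\cJ\Op\bigl(\zeta(m)\,b(\pi m,p)\bigr)+O(\e).
\]
It remains to use \eqref{eq:push} and to let $\delta\to0$. The last assertion follows from Theorem~\ref{thm:flow}.
\end{proof}

\begin{corollary}[Almost every wave packet]\label{cor}
There is a negligible set $\mathcal N\subset\R^{2n}$ with the following property. Let $(y,q)\notin\mathcal N$, and let $\chi$ be a unit vector such that
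\[
V(y)\chi=\mu\chi,\qquad\tfrac12|q|^2+\mu+U(y)<\Sigma_* .
\]
Then $\chi\in\cE_{m_0}$ for a unique $m_0$ over $y$, and the trajectory $(m_t,p_t)$ of $(m_0,q)$ is global. Let $\chi_t\in\cE_{m_t}$ be the parallel transport of $\chi$. For every $t\in\R$, the solution of \eqref{eq:S} with initial value $g^\e_{y,q}\otimes\chi$ satisfies
\[
\|\Psi^\e_t-f^\e_t\otimes\chi_t\|\to0,
\]
where $f_t^\e\in L^2(\R^n)$ has Wigner measure $\delta_{(x_t,p_t)}$.
\end{corollary}

\begin{proof}
Let $\mathcal N$ be the union of $(S\cup\Gamma\cup\pi(\cX))\times\R^n$ and of the projection of the exceptional set in Theorem~\ref{thm:flow}. It is negligible because $\cM$ has a countable atlas. The assertions on $m_0$ and its trajectory follow.

In a chart around $m_0$, let $\varphi_0^\e$ be the normalization of $g^\e_{y,q}P(\cdot)\chi$. Then $\cJ\varphi^\e_0-g^\e_{y,q}\otimes\chi\to0$, and $\varphi^\e_0$ has Wigner measure $\delta_{(m_0,q)}$. So Theorem~\ref{thm:classical} applies for every $T$, and $\varphi^\e_t$ has Wigner measure $\delta_{(m_t,p_t)}$.

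Choose $b\in C_c^\infty(\mathcal O_T;{\rm End}\,\cE)$ with $b(m_0,q)=\rho^\chi$. Then $\Op(b)\varphi^\e_0-\varphi^\e_0\to0$. By \eqref{eq:egorov}, $\Op(b_t)\varphi^\e_t-\varphi^\e_t\to0$, and $b_t(m_t,p_t)=\rho^{\chi_t}$. Since $\varphi^\e_t$ concentrates at $(m_t,p_t)$ and the frames are continuous, $\|({\rm Id}-\rho^{\chi_t})\cJ\varphi^\e_t\|\to0$. We may therefore take $f^\e_t(x)=\langle\chi_t,\Psi^\e_t(x)\rangle$.
\end{proof}

\end{document}
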